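\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\thalf}{\tfrac{1}{2}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bj}{\mathbf{j}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\ad}{ad}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Beyond the Burgess bound for anticyclotomic twists]{Subconvexity beyond the Burgess exponent for anticyclotomic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We improve the Burgess exponent $\frac{3}{16}$ to $\frac{23}{128}$ for the central Rankin--Selberg $L$-value of a fixed cusp form and a ring class character of squarefree conductor, over any number field.
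\end{abstract}

\maketitle

\section{Introduction}

Let $K/F$ be a quadratic extension of number fields, $\OO$ the ring of integers of $F$, and $\pi$ a cuspidal automorphic representation of $PGL_2(\A_F)$. Let $\chi$ be a ring class character of $K$, by which we mean a finite order character of $\A_K^\times/K^\times\A_F^\times$. Its conductor is the largest ideal $\fc\subset\OO$ such that $\chi$ is trivial on the local units of the order $\OO+\fc\OO_K$. The Rankin--Selberg convolution $L(s,\pi\times\chi)$ of $\pi$ with the theta series of $\chi$ has degree four over $F$. With $\pi$ and $K$ fixed, its conductor has size $(\N\fc)^4$, and one asks for
\[
L(\thalf,\pi\times\chi)\ll \big((\N\fc)^4\big)^{\kappa+\epsilon}
\]
with $\kappa$ as far as possible below the convexity exponent $\frac14$.

Some $\kappa<\frac14$ is admissible by work of Michel \cite{mic} and Harcos and Michel \cite{harmic} over $\mathbb{Q}$, and of Venkatesh \cite{ven} in general. See \cite{micven, humyan} for arbitrary Rankin--Selberg convolutions. Better exponents come from viewing $L(s,\pi\times\chi)$ as a character twist of the base change of $\pi$ to $K$. Wu \cite{wu} obtained
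\[
L(\thalf,\pi\times\chi)\ll (\N\fc)^{\frac34+\frac{\vartheta}{2}+\epsilon}
\]
in this way, where $\vartheta$ is any exponent towards the Ramanujan conjecture. Yang \cite{yan} removed $\vartheta$ from the bound for character twists, which gives
\begin{align}
\label{burgess} L(\thalf,\pi\times\chi)\ll (\N\fc)^{\frac34+\epsilon}.
\end{align}
This is the Burgess exponent $\kappa=\frac{3}{16}$. The Weyl exponent $\kappa=\frac16$ is known in several related problems which have extra structure: quadratic twists \cite{coniwa, petyou}, twists of high prime power conductor \cite{blomil}, and the spectral aspect \cite{bjn}. None of these methods applies to a general ring class character of prime conductor.

In this paper we improve on \eqref{burgess} for every squarefree conductor, with no condition on the order of $\chi$ or on the splitting of $\fc$ in $K$.

\begin{theorem}\label{main}
Let $K/F$ be a quadratic extension of number fields and $\pi$ a cuspidal automorphic representation of $PGL_2(\A_F)$. For every ring class character $\chi$ of $K$ with squarefree conductor $\fc$, we have
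\[
L(\thalf,\pi\times\chi)\ll_{\pi,K,\epsilon}(\N\fc)^{\frac{23}{32}+\epsilon}.
\]
\end{theorem}

\noindent Thus $\kappa=\frac{23}{128}$, which covers three eighths of the distance from the Burgess exponent to the Weyl exponent. The result is unconditional. For a classical example, let $F=\mathbb{Q}$, let $K$ be imaginary, and let $u$ be a fixed Hecke--Maass cusp form of level one. If $z_\fa$ runs over the CM points attached to the ideal classes of the order of squarefree conductor $c$, and $\chi$ has conductor $c$, then Waldspurger's formula turns Theorem \ref{main} into
\[
\sum_{\fa}\chi(\fa)u(z_\fa)\ll c^{\frac{55}{64}+\epsilon}.
\]
The exponent given by \eqref{burgess} is $\frac78$.

We deduce Theorem \ref{main} from an estimate for a ternary additive sum twisted by a character sum. Let $d=[F:\mathbb{Q}]$, and let $\BB(X)$ be the set of elements of $\OO$ all of whose conjugates have absolute value at most $X^{1/d}$. Let $\fq$ be a squarefree ideal of odd norm $q$ whose prime factors are unramified in $K$. For each $\fp\mid\fq$, let $\omega_\fp$ be a nontrivial character of $(\OO_K/\fp\OO_K)^\times$ which is trivial on $(\OO/\fp)^\times$, and extend it by zero to the non-units. Writing $\Nm$ for the relative norm, we define a function on $\mathbb{P}^1(\OO/\fp)$ by
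\begin{align}
\label{hdef} H_\fp(z)=\frac{1}{\sqrt{\N\fp}}\sum_{\substack{w\in\OO_K/\fp\OO_K\\ \Nm w=z}}\omega_\fp(1+w)
\end{align}
for $z\neq0,1,\infty$, and by $H_\fp(z)=0$ at these three points. Put $H_\fq=\prod_{\fp\mid\fq}H_\fp$.

\begin{theorem}\label{ternary}
Let $D,Y\ge1$ with $X=DY\le q$, and let $\fg\subset\OO$ be a nonzero ideal of norm at most $D$. Let $x_t$ and $y_l$ be complex numbers bounded by $1$, supported on the nonzero elements prime to $\fq\fg$ of $\BB(D)$ and $\BB(Y)$ respectively. Let $a_m$ and $b_m$ be complex numbers supported on $\BB(X)$ and bounded by $\N(m,\fg)^{1/2}$. Then
\[
\sum_{\substack{t,l,m,n\\ n-m=tl}}x_ty_la_mb_nH_\fq\Big(\frac mn\Big)\ll_{F,\epsilon}q^\epsilon X^{\frac53}\Big(1+\frac{XY}{q}\Big)^{\frac16}\Big(\frac qD+Dq^{\frac12}\Big)^{\frac16}.
\]
\end{theorem}

\noindent Here $(m,\fg)$ is the ideal $m\OO+\fg$. The ideal $\fg$ is needed only for composite conductors and can be ignored on a first reading. Estimating term by term gives $O(X^2q^\epsilon)$, which leads to \eqref{burgess}. At the critical length $X=q^{1/2}$, the theorem with $D=q^{1/4}$ saves a factor $q^{1/24}$.

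The route from $L$-values to sums of this kind goes back to Bykovskii \cite{byk}. To bound a twist of a fixed form by a character modulo $q$, he regarded the form as an oldform of level $q$ and applied the amplification method of Duke, Friedlander and Iwaniec \cite{dfi} in that family. Blomer and Harcos \cite{blohar} extended his argument. Fouvry, Kowalski and Michel \cite{fkm} extended it to general trace functions, and expressed the off-diagonal terms as complete character sums indexed by matrices. Yang \cite{yan} carried out the method over number fields with a relative trace formula. For a nonsplit torus the natural tool is Jacquet's relative trace formula \cite{jac}. The corresponding averages of $L(\thalf,\pi\times\chi)$ were used for hybrid subconvexity by Michel and Ramakrishnan \cite{micram} and by Feigon and Whitehouse \cite{feiwhi}. Square root cancellation in each complete character sum gives the Burgess exponent. To do better, one needs cancellation between different character sums.

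Our argument runs as follows. Waldspurger's formula reduces the problem to a toric period, which we bound by an amplified kernel of level $\fq$. The geometric side is a sum over quaternions of reduced norm $\ell=n-m$, where $\ell$ comes from the amplifier, weighted by $H_\fq(m/n)$. Each of $\ell$, $m$ and $n$ carries an arithmetic coefficient, so bounds for bilinear forms do not apply directly. We choose an amplifier which factors, so that $\ell=tl$, and we split $m$ and $n$ into short progressions with common difference $l$. On a pair of such progressions we are left with a small bilinear form, whose matrix depends on only one residue class $z$ modulo $\fq$. We remove the coefficients of $m$ and $n$ by passing to the operator norm of this matrix. Finally we average the sixth power of the norm over all $z$, using Deligne's theorem.

Shifting along progressions and then completing with H\"older's inequality is the method of Vinogradov and Burgess \cite{bur}. It was adapted to other exponential sums by Friedlander and Iwaniec \cite{friiwa}, and developed for bilinear forms by Kowalski, Michel and Sawin \cite{kms}. Traces of matrix powers have been used to bound bilinear forms with Kloosterman sums by Blomer and Pascadi \cite{blopas}. Our treatment of the complete sums follows Katz \cite{katz, katzsa} and Fouvry, Kowalski and Michel \cite{fkm2}.

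We write $\epsilon$ for an arbitrarily small positive number whose value may change from line to line. Implied constants may depend on $\epsilon$, $F$, $K$ and $\pi$. A product over $\fp\mid\fq$ of bounded factors is $O(q^\epsilon)$, and we use this without comment.

\section{Background}

\subsection{Integers of bounded size}\label{boxes}

For $X,X'\ge1$ we have $|\BB(X)|\asymp X$ and
\[
\BB(X)\BB(X')\subset\BB(XX'),\qquad \BB(X)\pm\BB(X)\subset\BB(2^dX).
\]
A nonzero element of an ideal $\fa$ has a conjugate of absolute value at least $(\N\fa)^{1/d}$. Hence each coset of $\fa$ has $O(1+X/\N\fa)$ points in $\BB(X)$, and $\fa$ itself has $O(X/\N\fa)$ nonzero points there. By Minkowski's second theorem, all successive minima of the lattice $\fa$ are $\asymp(\N\fa)^{1/d}$.

We use two forms of the divisor bound. Both follow from the divisor bound for ideals and Dirichlet's unit theorem. A nonzero element of $\OO$ is a product of two elements of $\BB(X)$ in $O(X^\epsilon)$ ways. It is also the relative norm of $O(X^\epsilon)$ elements of $\OO_K$ whose conjugates are bounded by $X$.

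\begin{lemma}\label{lattice}
Let $\fe$ be an ideal of norm $e$, and let $\Lambda\subset\OO^6$ be a sublattice of index $e^2$ containing $\fe\OO^6$. For $D\ge1$ we have
\[
|\Lambda\cap\BB(D)^6|\ll D^4+\frac{D^6}{e^2}.
\]
\end{lemma}

\begin{proof}
Let $s_1\le\dots\le s_{6d}$ be the successive minima of $\Lambda$. Then $1\ll s_i\ll e^{1/d}$ and $s_1\cdots s_{6d}\asymp e^2$. The number of points is
\[
\ll\prod_{i\le 6d}\Big(1+\frac{D^{1/d}}{s_i}\Big)\ll\max_{0\le r\le 6d}\frac{D^{r/d}}{s_1\cdots s_r}.
\]
The terms with $r\le4d$ are $O(D^4)$. For $r\ge4d$ we have $s_1\cdots s_r\gg e^{2-(6d-r)/d}=e^{r/d-4}$. Such a term is therefore $O(D^4(D/e)^{r/d-4})$, with $0\le r/d-4\le2$.
\end{proof}

\subsection{Quaternion algebras and Hecke operators}\label{quat}

Consider the quaternion algebras $B$ over $F$ which contain $K$ and to which $\pi$ has a Jacquet--Langlands transfer $\pi^B$. There are finitely many, since $B$ can ramify only at infinite places and at places where $\pi$ ramifies. Write each of them as
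\[
B=K\oplus K\bj,\qquad \bj^2=\Delta\in\OO,\qquad \bj x=\overline{x}\bj\quad(x\in K).
\]
The reduced norm is $\nrd(\alpha+\beta\bj)=\Nm\alpha-\Delta\Nm\beta$. Let $G=B^\times/F^\times$ and $T=K^\times/F^\times$, viewed as algebraic groups over $F$. Put $\A=\A_F$, $[G]=G(F)\backslash G(\A)$ and $[T]=T(F)\backslash T(\A)$. Since $K$ is a field, $[T]$ is compact.

Fix a finite set $S$ of places of $F$. We require it to contain the infinite places, the places where $K$ or $\pi$ ramifies, and the places dividing $2\Delta$ for each $B$. We also require that the rings of $S$-integers $\OO_S\subset F$ and $\OO_{K,S}\subset K$ be principal.

For $v\notin S$, choose $\mu_v\in\OO_{K,v}^\times$ with $\Nm\mu_v=\Delta$. Let $K_v$ act on itself by multiplication, and let $\bj$ act by $x\mapsto\mu_v\overline{x}$. This identifies
\[
R_v=\OO_{K,v}\oplus\OO_{K,v}\bj
\]
with the ring of $\OO_v$-linear endomorphisms of $\OO_{K,v}$. Let $U_v\subset G(F_v)$ and $T_v^\circ\subset T(F_v)$ be the images of $R_v^\times$ and $\OO_{K,v}^\times$. We normalize Haar measures so that both have volume one. By the choice of $S$, there is a compact set $\Omega\subset T(F_S)$ with
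\begin{align}
\label{omega} T(\A)=T(F)\,\Omega\prod_{v\notin S}T_v^\circ.
\end{align}

Given $\chi$ as in Theorem \ref{main}, let $\fq$ be the part of $\fc$ prime to $S$, and put $q=\N\fq$. Then $q\asymp\N\fc$. Only finitely many $\chi$ have a given conductor, so we may assume that $q$ is large. For $\fp\mid\fq$, the restriction of $\chi$ to $\OO_{K,\fp}^\times$ is a character $\omega_\fp$ of the kind used in \eqref{hdef}.

Let $S'=S\cup\{\fp:\fp\mid\fq\}$. For an ideal $\fa$ prime to $S'$, consider the set of $g\in\prod_{v\notin S'}R_v$ whose reduced norm generates $\fa$. Let $\mathcal{T}_\fa$ be $(\N\fa)^{-1/2}$ times the characteristic function of its image in $G(\A^{S'})$. This function is self-adjoint and acts on the spherical vector of $\pi^B$ by the real Hecke eigenvalue $\lambda(\fa)$. The functions $\mathcal{T}_\fa$ are multiplicative in $\fa$ under convolution, and for primes $\fl,\fl'$ we have
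\begin{align}
\label{hecke} \mathcal{T}_\fl*\mathcal{T}_{\fl'}=\mathcal{T}_{\fl\fl'}+\delta_{\fl=\fl'}\mathcal{T}_{\OO}.
\end{align}
By \cite{blobru}, we have $|\lambda(\fl)|\le\N\fl^{\vartheta}+\N\fl^{-\vartheta}$ for every prime $\fl\notin S$, with $\vartheta=\frac{7}{64}$. Any $\vartheta<\frac14$ would suffice for us.

\begin{lemma}\label{amp}
For all sufficiently large $A$, we have
\[
\sum_{\substack{A<\N\fl\le2A\\ \fl\text{ prime}}}|\lambda(\fl)|\gg A^{1-\epsilon}.
\]
\end{lemma}

\begin{proof}
The prime number theorem for $L(s,\pi\times\pi)$ gives $\sum\lambda(\fl)^2\gg A/\log A$, the higher prime powers being negligible since $\vartheta<\frac14$. The symmetric square lift \cite{geljac} and Rankin--Selberg theory give $\sum\lambda(\fl)^4\ll A^{1+\epsilon}$. The lemma follows from H\"older's inequality.
\end{proof}

\subsection{Waldspurger's formula}

For $\phi\in\pi^B$ and $\phi_v\in\pi_v^B$, put
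\[
P_\chi(\phi)=\int_{[T]}\phi(\tau)\chi(\tau)\,d\tau,\qquad I_v(\phi_v,\chi_v)=\int_{T(F_v)}\langle\pi^B_v(\tau)\phi_v,\phi_v\rangle\chi_v(\tau)\,d\tau.
\]
The local integral converges absolutely and is non-negative. If $v$ splits in $K$, it is a constant times the squared modulus of a Hecke integral in the Kirillov model. In that case it is not identically zero in $\phi_v$, for any unitary $\chi_v$. Let $\eta$ be the quadratic character of $K/F$.

\begin{theorem}\label{wald}
If $L(\thalf,\pi\times\chi)\ne0$, then $P_\chi$ is nonzero on $\pi^B$ for one of the algebras $B$ above. For any of these algebras, let $\phi=\otimes\phi_v\in\pi^B$ be a product of unit vectors. Let $\Sigma\supset S'$ be a finite set of places outside which $\phi_v$ is $U_v$-invariant. Then
\[
|P_\chi(\phi)|^2=c\,\frac{\zeta_F^\Sigma(2)\,L^\Sigma(\thalf,\pi\times\chi)}{L^\Sigma(1,\eta)\,L^\Sigma(1,\pi,\ad)}\prod_{v\in\Sigma}I_v(\phi_v,\chi_v).
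\]
Here the superscript indicates that the factors at $\Sigma$ are omitted, and $c>0$ depends only on the Haar measures.
\end{theorem}

\begin{proof}
See \cite{wal}, or \cite[Theorems 1.3 and 1.4]{yzz}.
\end{proof}

We now choose $\phi_v$ for $v\notin S$. For $v\notin S'$, let it be a $U_v$-invariant unit vector. For $\fp\mid\fq$, consider the tree of homothety classes of lattices in $K_\fp$. It has the adjacent vertices
\[
o=[\OO_{K,\fp}],\qquad o'=[\OO_\fp+\fp\OO_{K,\fp}].
\]
Let $\phi_\fp$ be a unit vector fixed by the stabilizer of $o'$. In particular, $\phi_\fp$ is fixed by the Iwahori subgroup $U_\fp'$ which stabilizes both vertices. This subgroup has index $\N\fp+1$ in $U_\fp$.

\begin{lemma}\label{period}
There is a finite list of pairs $(B,\phi_S)$ with $\phi_S\in\otimes_{v\in S}\pi_v^B$, depending only on $\pi$ and $K$, with the following property. For every $\chi$ as in Theorem \ref{main}, one of the resulting automorphic forms $\phi=\phi_S\otimes\bigotimes_{v\notin S}\phi_v$ has norm one and satisfies
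\[
L(\thalf,\pi\times\chi)\ll q^{1+\epsilon}|P_\chi(\phi)|^2.
\]
\end{lemma}

\begin{proof}
We may suppose that the $L$-value is nonzero, and we choose $B$ by Theorem \ref{wald}. Then $I_v(\cdot,\chi_v)$ is not identically zero for any $v\in S$.

If $v\in S$ is infinite or does not split in $K$, there are finitely many possibilities for $\chi_v$. We fix a vector with $I_v>0$ for each one that occurs. If $v\in S$ is finite and split, then $\chi_v$ lies in a fixed compact set, because $\fc$ is squarefree. Since $I_v(\phi_v,\chi_v)$ is continuous in $\chi_v$, finitely many vectors suffice to make $I_v\gg1$ on this set.

Now let $\fp\mid\fq$ and $p=\N\fp$. We have $\langle\pi_\fp(\tau)\phi_\fp,\phi_\fp\rangle=\Phi(\mathrm{dist}(o',\tau o'))$, where $\Phi$ is the spherical function. It satisfies $\Phi(0)=1$ and
\[
1-\Phi(2)=\frac{(p+1)^2-p\lambda(\fp)^2}{p(p+1)}\gg1.
\]
The group $T_\fp^\circ$ acts on the neighbours of $o$ through its quotient $(\OO_K/\fp\OO_K)^\times/(\OO/\fp)^\times$. This quotient has order $p+1$ if $\fp$ is inert and $p-1$ if $\fp$ splits, and the stabilizer of $o'$ in it is trivial. Since $\omega_\fp$ is nontrivial, the contribution of $T_\fp^\circ$ to $I_\fp$ is $(1-\Phi(2))/(p\pm1)$.

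If $\fp$ is inert, then $T_\fp^\circ=T(F_\fp)$. If $\fp$ splits, then $T(F_\fp)$ acts by translations on an apartment which contains $o$ but not $o'$. For $\tau\notin T_\fp^\circ$ we therefore have $\mathrm{dist}(o',\tau o')=2+\mathrm{dist}(o,\tau o)$. This is constant on the coset $\tau T_\fp^\circ$, so the coset contributes zero. In both cases $I_\fp\gg1/p$.

Finally apply Theorem \ref{wald} with $\Sigma=S'$. The omitted finite Euler factors change the result by a factor $O(q^\epsilon)$.
\end{proof}

\subsection{Character sums}

In this subsection we fix $\fp\mid\fq$ and write $k=\OO/\fp$, $k'=\OO_K/\fp\OO_K$, $p=|k|$, $\omega=\omega_\fp$ and $H=H_\fp$. Since $\omega(\overline{x})=\overline{\omega(x)}$, the substitution $w\mapsto\overline{w}$ shows that $H$ is real. The sum that will arise on the geometric side is
\[
J_\fp(\alpha,\beta)=\sum_{\substack{u\in k'\\ \Nm u=1}}\omega(\alpha+\beta u)\qquad(\alpha,\beta\in k').
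\]
It has at most $p+1$ terms.

\begin{lemma}\label{jsum}
If $\alpha$ and $\beta$ are units with $\Nm\alpha\ne\Nm\beta$, then
\[
J_\fp(\alpha,\beta)=\sqrt{p}\,\omega(\alpha)H\Big(\frac{\Nm\beta}{\Nm\alpha}\Big).
\]
On the set of pairs in which $\alpha$ is a unit and $\beta$ is not, $J_\fp$ is a sum of at most three products $f_1(\alpha)f_2(\beta)$ with $|f_1|\le1$ and $|f_2|\le p+1$. The same holds on the set of pairs in which $\beta$ is a unit and $\alpha$ is not.
\end{lemma}

\begin{proof}
For the first claim, substitute $w=\beta u/\alpha$. If $\alpha=0$ or $\beta=0$, then $J_\fp$ is a function of the other variable alone. Nonzero non-units exist only when $k'=k\times k$. In that case $\omega(x_1,x_2)=\xi(x_1)\overline{\xi}(x_2)$ for a nontrivial character $\xi$ of $k^\times$, and
\[
J_\fp(\alpha,\beta)=\sum_{u\in k^\times}\xi(\alpha_1+\beta_1u)\,\overline{\xi}(\alpha_2+\beta_2u^{-1}).
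\]
If $\beta_2$ is the only vanishing coordinate, this equals $-\omega(\alpha)$. If $\alpha_2$ is the only one, it equals
\[
\xi(\alpha_1^2)\,\overline{\xi}(\beta_1\beta_2)\sum_{u\in k^\times}\xi(u(1+u)).
\]
The cases of $\beta_1$ and $\alpha_1$ are symmetric.
\end{proof}

\begin{lemma}\label{products}
We have $|H(z)|\le2$. Let $(u_s,v_s)$, for $1\le s\le6$, be pairs in $k^2$ with $u_s\ne v_s$. Suppose that the set $\{u_1,v_1\}$ differs from $\{u_s,v_s\}$ for every $s\ge2$. Then
\[
\sum_{z\in k}\prod_{s=1}^6H\Big(\frac{z+u_s}{z+v_s}\Big)\ll\sqrt{p},
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
We first realize $H$ as a trace function. Let $\mathcal{L}_\omega$ be the rank one sheaf attached to $\omega$ by the Lang torsor on the torus $\mathrm{Res}_{k'/k}\mathbb{G}_m$. On the open set where $w$ and $1+w$ are both invertible, consider the sheaf $\mathcal{L}_\omega(1+w)$ and the norm map to $\mathbb{G}_m$. Put
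\[
\mathcal{F}=R^1\Nm_!\mathcal{L}_\omega(1+w).
\]
Over $\overline{k}$ the torus is $\mathbb{G}_m^2$, the norm is $w_1w_2$, and $\mathcal{L}_\omega$ becomes $\mathcal{L}_\xi\boxtimes\mathcal{L}_{\xi^{-1}}$ for a nontrivial Kummer character $\xi$.

For $z\ne0,1$, the fibre over $z$ is the $w_1$-line with $0,-1,-z,\infty$ removed. The sheaf has nontrivial tame monodromy at each of these four points. Its compactly supported cohomology is therefore concentrated in degree one, where it has dimension two and is pure of weight one. Thus the trace of $\mathcal{F}$ at $z$ is $-\sqrt{p}\,H(z)$, and $|H(z)|\le2$.

Geometrically, $\mathcal{F}$ is the multiplicative convolution of $\mathcal{L}_\xi(1+w)$ and $\mathcal{L}_{\xi^{-1}}(1+w)$. This is the hypergeometric sheaf with characters $(1,1)$ at $0$ and $(\xi,\xi^{-1})$ at $\infty$. By \cite[Theorem 8.4.2]{katz}, it is lisse and geometrically irreducible on $\mathbb{P}^1\setminus\{0,1,\infty\}$, and tame. Its local monodromy at $0$ and at $1$ is unipotent and nontrivial. At $\infty$ it is $\xi\oplus\xi^{-1}$ if $\xi^2\ne1$, and a single Jordan block with character $\xi$ if $\xi^2=1$.

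It follows that $\det\mathcal{F}$ is everywhere unramified, hence geometrically trivial. The geometric monodromy group is then an irreducible algebraic subgroup of $SL_2$ containing a nontrivial unipotent element, so it is $SL_2$. Also, none of the three local monodromies is scalar.

Let $\mathcal{F}_s$ be the pullback of $\mathcal{F}$ by $z\mapsto(z+u_s)/(z+v_s)$, and let $\rho_s$ be its geometric monodromy representation. The three dimensional representation $\ad\rho_s$ is irreducible, and it is ramified exactly at $-u_s$, $-v_s$ and $\infty$. By hypothesis, $\ad\rho_1$ is thus not isomorphic to $\ad\rho_s$ for any $s\ge2$.

Suppose that $\rho_1\otimes\dots\otimes\rho_6$ has a nonzero coinvariant. Then the dual of $\rho_1$ is a quotient of $\rho_2\otimes\dots\otimes\rho_6$. Hence $\rho_1$ factors through an algebraic representation $\Gamma\to SL_2$, where $\Gamma\subset SL_2^5$ is the Zariski closure of the image of $(\rho_2,\dots,\rho_6)$. This representation is surjective. So $\ad\rho_1$ is a quotient of
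\[
\mathrm{Lie}\,\Gamma\subset\ad\rho_2\oplus\dots\oplus\ad\rho_6,
\]
and it must be isomorphic to one of the summands. This is a contradiction.

Therefore $H^2_c$ of $\mathcal{F}_1\otimes\dots\otimes\mathcal{F}_6$ vanishes on the affine line with the points $-u_s,-v_s$ removed. This sheaf is tame of rank $64$ with at most $13$ punctures, so $H^1_c$ has bounded dimension by the Euler--Poincar\'e formula. The summand in the lemma vanishes at the removed points. The bound now follows from the trace formula and Deligne's theorem \cite{del}.
\end{proof}

\section{Preliminary work}

In this section we reduce Theorem \ref{main} to a sum over quaternions, and write that sum in coordinates. Fix one of the pairs $(B,\phi_S)$ of Lemma \ref{period}. By a theorem of Harish-Chandra (see \cite[Section 4.3]{borjac}), we can fix $f_S\in C_c^\infty(G(F_S))$ with $\pi^B(f_S)\phi_S=\phi_S$. Put $h_S=f_S*f_S^*$, where $f^*(g)=\overline{f(g^{-1})}$.

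Our amplifier is a product of two shorter ones. Let
\begin{align}
\label{lengths} A_1=q^{\frac18},\qquad A_2=q^{\frac{5}{32}},\qquad A=A_1A_2=q^{\frac{9}{32}},
\end{align}
and define
\[
\mathcal{A}_i=\sum_{\substack{A_i<\N\fl\le2A_i\\ \fl\notin S'\text{ prime}}}\mathrm{sgn}(\lambda(\fl))\,\mathcal{T}_\fl,\qquad \mathcal{A}=\mathcal{A}_1*\mathcal{A}_2.
\]
The two sets of primes are disjoint. Only $O(1)$ primes in these ranges divide $\fq$. By Lemma \ref{amp}, $\mathcal{A}$ therefore acts on $\phi$ by a scalar $\lambda_{\mathcal{A}}\gg A^{1-\epsilon}$.

For $\fp\mid\fq$, let $f_\fp$ be $\N\fp+1$ times the characteristic function of $U_\fp'$. For $\gamma\in G(F)$ put
\[
C(\gamma)=\prod_{\fp\mid\fq}C_\fp(\gamma),\qquad C_\fp(\gamma)=\int_{T_\fp^\circ}\int_{T_\fp^\circ}f_\fp(\tau_1^{-1}\gamma\tau_2)\,\omega_\fp(\tau_1/\tau_2)\,d\tau_1d\tau_2.
\]

\begin{lemma}\label{suffices}
Theorem \ref{main} holds provided that, uniformly for $\tau_1,\tau_2\in\Omega$,
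\begin{align}
\label{need} \sum_{\gamma\in G(F)}h_S(\tau_1^{-1}\gamma\tau_2)\,(\mathcal{A}*\mathcal{A})(\gamma)\,C(\gamma)\ll q^\epsilon A.
\end{align}
\end{lemma}

\begin{proof}
Let $f=f_S\otimes\bigotimes_{\fp\mid\fq}f_\fp\otimes\mathcal{A}$. This function acts on $\phi$ by $\lambda_{\mathcal{A}}$, so
\[
\lambda_{\mathcal{A}}P_\chi(\phi)=\int_{[G]}\phi(g)\Theta(g)\,dg,\qquad\Theta(g)=\int_{[T]}\sum_{\gamma\in G(F)}f(\tau^{-1}\gamma g)\chi(\tau)\,d\tau.
\]
The function $\Theta$ is continuous and compactly supported on $[G]$. The Cauchy--Schwarz inequality and unfolding give
\[
\lambda_{\mathcal{A}}^2|P_\chi(\phi)|^2\le\|\Theta\|^2=\int_{[T]}\int_{[T]}\sum_{\gamma\in G(F)}(f*f^*)(\tau_1^{-1}\gamma\tau_2)\,\chi(\tau_1/\tau_2)\,d\tau_1d\tau_2.
\]
Here $f_\fp*f_\fp^*=f_\fp$ and $\mathcal{A}^*=\mathcal{A}$. Translate each $\tau_i$ by $\prod_{v\notin S}T_v^\circ$ and average over the translation. By \eqref{omega}, the double integral is at most a constant times the supremum of the absolute value of the left hand side of \eqref{need}. Thus \eqref{need} gives $|P_\chi(\phi)|^2\ll q^\epsilon/A$. Lemma \ref{period} then gives
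\[
L(\thalf,\pi\times\chi)\ll q^{1+\epsilon}/A=q^{\frac{23}{32}+\epsilon}.\qedhere
\]
\end{proof}

We next evaluate $C_\fp(\gamma)$. It vanishes unless $\gamma\in U_\fp$, so let $\gamma$ be represented by $\alpha+\beta\bj\in R_\fp^\times$. Use the notation $k,k',p$ of Section 2.4. The group $U_\fp'$ is the stabilizer in $U_\fp$ of the line $k\subset k'$. Hence $\tau_1^{-1}\gamma\tau_2\in U_\fp'$ if and only if $\tau_1$ spans the same line in $k'$ as $\alpha\tau_2+\beta\mu_\fp\overline{\tau_2}$. As $\tau_2$ runs over $k'^\times/k^\times$, the quotient $\overline{\tau_2}/\tau_2$ runs once over the elements of norm one. Therefore
\begin{align}
\label{ceval} C_\fp(\alpha+\beta\bj)=\frac{p+1}{(p\pm1)^2}\,J_\fp(\alpha,\beta\mu_\fp).
\end{align}

For an ideal $\fa$ prime to $S'$, define
\[
\mathcal{S}(\fa)=\sum_{\gamma\in G(F)}h_S(\tau_1^{-1}\gamma\tau_2)\,\mathcal{T}_\fa(\gamma)\,C(\gamma).
\]
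We call $\ell\in\OO$ a \emph{balanced generator} of $\fa$ if it generates $\fa\OO_S$, its valuations at the finite places of $S$ are $O(1)$, and all its conjugates have absolute value $\asymp(\N\fa)^{1/d}$. Balanced generators exist, by Dirichlet's unit theorem and because the primes in $S$ generate the class group. We fix one for each $\fa$ and denote it by $[\fa]$. The product $[\fa_1][\fa_2]$ is a balanced generator of $\fa_1\fa_2$.

\begin{lemma}\label{coords}
There are a finite set $\mathcal{V}\subset\OO\cap\OO_S^\times$ and a constant $c_0$ with the following property. Let $Z\ge1$, and let $\mathcal{R}(Z)$ be the set of elements of $\OO_K$ whose conjugates are bounded by $c_0Z^{1/(2d)}$. If $\N\fa\asymp Z$ and $\ell$ is a balanced generator of $\fa$, then
\begin{align}
\label{sa} \mathcal{S}(\fa)=\frac{1}{2\sqrt{\N\fa}}\sum_{\nu\in\mathcal{V}}\ \sum_{\substack{\alpha,\beta\in\mathcal{R}(Z)\\ \Nm\alpha-\Delta\Nm\beta=\nu\ell}}W(\alpha,\beta)\,C(\alpha+\beta\bj).
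\end{align}
The function $W$ depends on $Z,\tau_1,\tau_2$, but not otherwise on $\fa$ or $\ell$. It is an integral of products $\psi_1(\alpha)\psi_2(\beta)$ with $|\psi_1|=|\psi_2|=1$, against a measure of total variation $O(1)$.
\end{lemma}

\begin{proof}
Let $\mathcal{V}$ be a set of representatives for $\OO_S^\times$ modulo squares. Suppose that $\mathcal{T}_\fa(\gamma)\ne0$ and that $\gamma\in U_\fp$ for all $\fp\mid\fq$. Since $\OO_S$ is principal, $\gamma$ has a representative $\alpha+\beta\bj$ with $\alpha,\beta\in\OO_{K,S}$ whose reduced norm generates $\fa\OO_S$. It is unique up to $\OO_S^\times$. So exactly two representatives have reduced norm in $\mathcal{V}\ell$. Conversely, every $\alpha+\beta\bj$ with $\alpha,\beta\in\OO_{K,S}$ and reduced norm in $\mathcal{V}\ell$ represents such a $\gamma$.

Let $\rho\in F_S^\times$ equal $Z^{1/(2d)}$ at the infinite places and $1$ at the finite places of $S$. The elements $\nu\ell/\rho^2$ lie in a fixed compact subset of $F_S^\times$. The map $B_S^\times\to G(F_S)\times F_S^\times$ given by projection and reduced norm is proper. Hence, if also $h_S(\tau_1^{-1}\gamma\tau_2)\ne0$, then $(\alpha+\beta\bj)/\rho$ lies in a fixed compact subset of $B_S^\times$. Multiply $\mathcal{V}$ by the square of a fixed $S$-unit which is highly divisible by every finite place of $S$. We then have $\mathcal{V}\subset\OO$ and $\alpha,\beta\in\mathcal{R}(Z)$ for a suitable $c_0$.

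Now fix $w\in C_c^\infty(F_S^\times)$ equal to $1$ at all of the elements $\nu\ell/\rho^2$, and put
\[
W_0(g)=h_S(\tau_1^{-1}g\tau_2)\,w(\nrd g),\qquad W(\alpha,\beta)=W_0\big((\alpha+\beta\bj)/\rho\big).
\]
This gives \eqref{sa}. Extended by zero, $W_0$ is a smooth compactly supported function on the additive group $B_S=K_S\oplus K_S\bj$. As $\tau_1,\tau_2$ vary in $\Omega$, these functions have bounded support and bounded derivatives, and at the finite places they are invariant under a fixed open subgroup. Their Fourier transforms therefore have bounded $L^1$-norm. Fourier inversion gives the last claim.
\end{proof}

\section{The geometric side}

In this section we prove \eqref{need}, assuming Theorem \ref{ternary}. In \eqref{sa} we write
\[
n=\Nm\alpha,\qquad m=\Delta\Nm\beta.
\]
Then $m,n\in\BB(O(Z))$, and $n-m=\nu\ell$ is prime to $\fq$. Call a term \emph{singular} if $mn=0$, and \emph{regular} otherwise. Accordingly write $\mathcal{S}=\mathcal{S}^{\rm sing}+\mathcal{S}^{\rm reg}$.

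\subsection{Termwise estimates}

Suppose that $\N\fa\le q$. Since $K$ is a field, a singular term has $\alpha=0$ or $\beta=0$. There are $O(q^\epsilon)$ such terms by the divisor bound. By \eqref{ceval} we always have $C(\gamma)\ll q^\epsilon$, so
\begin{align}
\label{sing} \mathcal{S}^{\rm sing}(\fa)\ll q^\epsilon(\N\fa)^{-\frac12}.
\end{align}
For a regular term, \eqref{ceval} and Lemmas \ref{jsum} and \ref{products} give
\[
C(\alpha+\beta\bj)\ll q^{-\frac12+\epsilon}\,\N(m,\fq)^{\frac12}\N(n,\fq)^{\frac12}\ll q^{-\frac12+\epsilon}\big(\N(m,\fq)+\N(n,\fq)\big).
\]
Given $\nu$, each of $m$ and $n$ determines the other, and they arise from $O(q^\epsilon)$ pairs $(\alpha,\beta)$. The sum of $\N(m,\fq)$ over the nonzero $m\in\BB(O(Z))$ is $O(q^\epsilon Z)$ by Section \ref{boxes}. Hence
\begin{align}
\label{reg} \mathcal{S}^{\rm reg}(\fa)\ll q^{-\frac12+\epsilon}(\N\fa)^{\frac12}.
\end{align}

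By \eqref{hecke} we can write
\[
\mathcal{A}_i*\mathcal{A}_i=e_i\mathcal{T}_\OO+\sum_{\fa_i}c_i(\fa_i)\mathcal{T}_{\fa_i},
\]
where $e_i\ll A_i$, $|c_i(\fa_i)|\le2$, and $\fa_i$ runs over products of two of the primes in $\mathcal{A}_i$. In particular $\N\fa_i\asymp A_i^2$. The left hand side of \eqref{need} equals
\[
e_1e_2\mathcal{S}(\OO)+e_2\sum_{\fa_1}c_1(\fa_1)\mathcal{S}(\fa_1)+e_1\sum_{\fa_2}c_2(\fa_2)\mathcal{S}(\fa_2)+\sum_{\fa_1,\fa_2}c_1(\fa_1)c_2(\fa_2)\mathcal{S}(\fa_1\fa_2).
\]
By \eqref{sing} and \eqref{reg}, the first three terms are
\[
\ll q^\epsilon A\big(1+A_1^2q^{-\frac12}+A_2^2q^{-\frac12}\big)\ll q^\epsilon A.
\]
By \eqref{sing}, the singular part of the last term is also $O(q^\epsilon A)$. It remains to prove that
\begin{align}
\label{need2} \sum_{\fa_1,\fa_2}c_1(\fa_1)c_2(\fa_2)\mathcal{S}^{\rm reg}(\fa_1\fa_2)\ll q^\epsilon A.
\end{align}
The estimate \eqref{reg} would give this only for $A\le q^{1/4}$.

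\subsection{Application of Theorem \ref{ternary}}

Apply Lemma \ref{coords} with $Z=A^2$ and $\ell=[\fa_1][\fa_2]$. We may fix $\nu$ and replace $W(\alpha,\beta)$ by $\psi_1(\alpha)\psi_2(\beta)$. Put $t=\nu[\fa_1]$ and $l=[\fa_2]$, so that $n-m=tl$. These elements are prime to $\fq$, and they determine $\fa_1$ and $\fa_2$. For a sufficiently large constant $c_1'$, set
\[
D=c_1'q^{\frac14},\qquad Y=c_1'q^{\frac{5}{16}},\qquad X=DY\asymp q^{\frac{9}{16}}.
\]
Then $t\in\BB(D)$, $l\in\BB(Y)$ and $m,n\in\BB(X)$.

At the cost of a factor $q^\epsilon$, we may also fix
\[
\fg_1=(m,\fq),\qquad\fg_2=(n,\fq).
\]
These are conditions on $\beta$ alone and on $\alpha$ alone. The two ideals are coprime, because $n-m$ is prime to $\fq$. Put $\fg=\fg_1\fg_2$, $g=\N\fg$ and $\fq_0=\fq\fg^{-1}$.

Use \eqref{ceval}, with the first part of Lemma \ref{jsum} for $\fp\mid\fq_0$ and the second part for $\fp\mid\fg$. Since $\Nm(\beta\mu_\fp)=m$, this writes $C(\alpha+\beta\bj)$ as a sum of $O(q^\epsilon)$ functions of the form
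\[
\Big(\frac gq\Big)^{\frac12}f_1(\alpha)f_2(\beta)H_{\fq_0}\Big(\frac mn\Big),\qquad f_1,f_2\ll q^\epsilon.
\]
We now sum over the $O(q^\epsilon)$ values of $\alpha$ which give each $n$, and of $\beta$ which give each $m$. We absorb $c_i(\fa_i)A_i(\N\fa_i)^{-1/2}$ into coefficients of $t$ and $l$. It follows that the left hand side of \eqref{need2} is bounded by $q^{-1/2+\epsilon}A^{-1}$ times the supremum of $|\mathcal{E}|$ over sums
\[
\mathcal{E}=\sum_{n-m=tl}x_ty_la_mb_nH_{\fq_0}\Big(\frac mn\Big).
\]
Here $|x_t|,|y_l|\le1$. The coefficient $a_m$ is supported on the nonzero elements of $\fg_1\cap\BB(X)$ and is bounded by $(\N\fg_1)^{1/2}$. The same holds for $b_n$ with $\fg_2$ in place of $\fg_1$. We claim that
\begin{align}
\label{need3} \mathcal{E}\ll q^{\frac{17}{16}+\epsilon}.
\end{align}
This gives \eqref{need2}, since $\frac{17}{16}-\frac12-\frac{9}{32}=\frac{9}{32}$.

\subsubsection{Case I} Suppose that $g>q^{1/8}$. There are $O(X^2/g)$ pairs $(m,n)$, and each arises from $O(q^\epsilon)$ pairs $(t,l)$. Thus
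\[
\mathcal{E}\ll q^\epsilon X^2g^{-\frac12}\ll q^{\frac98-\frac1{16}+\epsilon}=q^{\frac{17}{16}+\epsilon}.
\]

\subsubsection{Case II} Suppose that $g\le q^{1/8}$. Then $q^{7/8}\le\N\fq_0\le q$. In particular $X\le\N\fq_0$, $XY\ll\N\fq_0$ and $g\le D$. Theorem \ref{ternary}, applied with the modulus $\fq_0$, gives
\[
\mathcal{E}\ll q^\epsilon X^{\frac53}\Big(\frac qD+Dq^{\frac12}\Big)^{\frac16}\ll q^{\frac{15}{16}+\frac18+\epsilon}=q^{\frac{17}{16}+\epsilon}.
\]
This proves \eqref{need3}. By Lemma \ref{suffices}, Theorem \ref{main} now follows from Theorem \ref{ternary}.

\section{The ternary sum}

In this section we prove Theorem \ref{ternary}. Let $\mathcal{E}$ denote the sum in its statement. All coefficients are extended by zero to $\OO$.

\subsection{Application of H\"older's inequality}

Put $\mathcal{I}=\BB(2^dD)$. Given $l$ and any $i\in\BB(D)$, substitute
\[
m=r+il,\qquad n=r+jl,\qquad j=i+t.
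\]
In every nonzero term we have $r\in\BB(2^dX)$ and $j\in\mathcal{I}$. Averaging over $i$ gives the identity
\begin{align}
\label{shift} \mathcal{E}=\frac{1}{|\BB(D)|}\sum_ly_l\sum_{r\in\BB(2^dX)}\ \sum_{i\in\BB(D)}\sum_{j\in\mathcal{I}}a_{r+il}\,b_{r+jl}\,M_{r/l}(i,j).
\end{align}
Here $r/l$ is computed in $\OO/\fq$, and for $z\in\OO/\fq$ the matrix $M_z$ is defined by
\[
M_z(i,j)=x_{j-i}\,H_\fq\Big(\frac{z+i}{z+j}\Big)\qquad(i,j\in\mathcal{I}).
\]
The entry is understood to be zero when $x_{j-i}=0$. Otherwise $j-i$ is prime to $\fq$, so the ratio is a well defined point of $\mathbb{P}^1(\OO/\fp)$ for each $\fp\mid\fq$.

Since $l$ is prime to $\fg$ and $\N\fg\le D$, we have
\[
\sum_{i\in\mathcal{I}}|a_{r+il}|^2\le\sum_{i\in\mathcal{I}}\N(r+il,\fg)\ll\sum_{\fa\mid\fg}\N\fa\Big(1+\frac{D}{\N\fa}\Big)\ll q^\epsilon D.
\]
The same holds for $b$. The inner double sum in \eqref{shift} is therefore $O(q^\epsilon D\|M_{r/l}\|)$, where $\|\cdot\|$ is the operator norm. Thus
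\[
\mathcal{E}\ll q^\epsilon\sum_{z\in\OO/\fq}\varrho(z)\|M_z\|,
\]
where $\varrho(z)$ counts the pairs $(r,l)$ with $r\in\BB(2^dX)$, $y_l\ne0$ and $r\equiv zl\pmod\fq$.

Clearly $\sum_z\varrho(z)\ll XY$. The sum $\sum_z\varrho(z)^2$ counts the solutions of $rl'\equiv r'l\pmod\fq$. Given $r$ and $l'$, there are $O(1+XY/q)$ possible values of $r'l$. Each nonzero value arises from $O(q^\epsilon)$ pairs $(r',l)$. If $r'=0$, then $r\in\fq$, and there are $O((1+X/q)Y^2)$ such solutions in all. Since $Y\le X$, we get
\[
\sum_z\varrho(z)^2\ll q^\epsilon XY\Big(1+\frac{XY}{q}\Big).
\]
H\"older's inequality now gives
\begin{align}
\nonumber \mathcal{E}&\ll q^\epsilon\Big(\sum_z\varrho(z)\Big)^{\frac23}\Big(\sum_z\varrho(z)^2\Big)^{\frac16}\Big(\sum_z\|M_z\|^6\Big)^{\frac16}\\
\label{holder}&\ll q^\epsilon(XY)^{\frac56}\Big(1+\frac{XY}{q}\Big)^{\frac16}\Big(\sum_{z\in\OO/\fq}\|M_z\|^6\Big)^{\frac16}.
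\end{align}

\subsection{Application of Deligne's theorem}

It remains to bound the complete sum in \eqref{holder}.

\begin{lemma}\label{sixth}
We have
\[
\sum_{z\in\OO/\fq}\|M_z\|^6\ll q^\epsilon\big(D^4q+D^6q^{\frac12}\big).
\]
\end{lemma}

\begin{proof}
We have $\|M_z\|^6\le\mathrm{tr}\,(M_zM_z^*)^3$, and this trace equals
\[
\sum_{\mathbf{i}\in\mathcal{I}^6}M_z(i_1,i_2)\overline{M_z(i_3,i_2)}M_z(i_3,i_4)\overline{M_z(i_5,i_4)}M_z(i_5,i_6)\overline{M_z(i_1,i_6)}.
\]
Let $E=\{(1,2),(3,2),(3,4),(5,4),(5,6),(1,6)\}$. Recall that $H_\fp$ is real and $|x_t|\le1$. Summing over $z$ and using the Chinese remainder theorem, we obtain
\begin{align}
\label{walks} \sum_{z\in\OO/\fq}\|M_z\|^6\le\sum_{\mathbf{i}}\ \prod_{\fp\mid\fq}\Big|\sum_{z\in\OO/\fp}\ \prod_{(s,s')\in E}H_\fp\Big(\frac{z+i_s}{z+i_{s'}}\Big)\Big|.
\end{align}
Here $\mathbf{i}$ runs over the elements of $\mathcal{I}^6$ such that $i_s-i_{s'}$ is prime to $\fq$ for all $(s,s')\in E$.

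Fix $\fp\mid\fq$, and view $i_1,\dots,i_6$ as a closed walk of six steps on $\OO/\fp$. Suppose that it visits at least five distinct points. Then it uses at least four distinct undirected edges, so some edge is traversed exactly once. By Lemma \ref{products}, the local sum in \eqref{walks} is then $O((\N\fp)^{1/2})$. In all cases it is $O(\N\fp)$.

Let $\fe$ be the product of those $\fp\mid\fq$ modulo which $i_1,\dots,i_6$ take at most four distinct values. The product in \eqref{walks} is $O(q^{1/2+\epsilon}(\N\fe)^{1/2})$.

We count the $\mathbf{i}$ with a given $\fe$. For each $\fp\mid\fe$, there is a partition of $\{1,\dots,6\}$ into four nonempty blocks such that $i_s$ is constant modulo $\fp$ on each block. There are $O(q^\epsilon)$ ways to choose these partitions. Each choice confines $\mathbf{i}$ to a sublattice of $\OO^6$ of index $(\N\fe)^2$ which contains $\fe\OO^6$. By Lemma \ref{lattice}, the right hand side of \eqref{walks} is therefore
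\[
\ll q^{\frac12+\epsilon}\sum_{\fe\mid\fq}(\N\fe)^{\frac12}\Big(D^4+\frac{D^6}{(\N\fe)^2}\Big)\ll q^\epsilon\big(D^4q+D^6q^{\frac12}\big).\qedhere
\]
\end{proof}

Insert Lemma \ref{sixth} into \eqref{holder} and use $XY=X^2/D$. This gives
\[
\mathcal{E}\ll q^\epsilon X^{\frac53}\Big(1+\frac{XY}{q}\Big)^{\frac16}\Big(\frac{D^4q+D^6q^{1/2}}{D^5}\Big)^{\frac16},
\]
which is Theorem \ref{ternary}.

\end{document}
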